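\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}

\begin{document}
\title[Nonrigid Ricci shrinkers with CSC]
{Ricci Shrinkers with Constant Scalar Curvature Need Not Be Rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every sufficiently large dimension $n$ we construct a complete gradient
Ricci shrinker $(M^n,g,f)$ with
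\[
\Ric+\nabla^2f=\frac12g,\qquad R\equiv\frac{n-3}{2},
\]
which is not rigid. This disproves Cao's conjecture. The examples have bounded
curvature and nonnegative Ricci curvature, and their universal covers do not
split off a line. The proof rests on an exact lifting theorem, which turns
solutions of the soliton equation coupled to sphere-valued eigenmaps into Ricci
shrinkers.
\end{abstract}
\maketitle

\section{Introduction}

A Ricci shrinker is a complete Riemannian manifold $(M^n,g)$ with a function
$f$ such that $\Ric+\nabla^2f=\lambda g$, where $\lambda>0$. The usual
normalization is $\lambda=\frac12$. Shrinkers model finite-time singularities of
the Ricci flow. Following Petersen--Wylie \cite{PW}, a shrinker is \emph{rigid}
if it is a finite quotient of the product of a compact Einstein manifold and a
Gaussian soliton. Its Ricci eigenvalues are then $0$ and $\lambda$, so its
scalar curvature $R$ is constant. Huai-Dong Cao conjectured the converse: a
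shrinker with constant scalar curvature should be rigid; see \cite{CZ}.

There is considerable evidence for the conjecture. Fern\'andez-L\'opez and
Garc\'ia-R\'io \cite{FG} showed that $R=k\lambda$ for an integer $k$, and proved
rigidity when $k=n-1$ or when the Ricci tensor has constant rank. Cheng and Zhou
\cite{CZ} settled dimension four. Li, Li, Ou, Qu, Wu and Zhou \cite{LLOQWZ}
proved rigidity when the minimum set of $f$ is totally geodesic. Hor\'acio
\cite{H2} settled dimension five and, using \cite{LLOQWZ}, all cases with
$k\le3$. The K\"ahler case was proved in all dimensions by Li--Ou--Wu--Zhou
\cite{LOWZ} and by Hor\'acio \cite{H1}; see also \cite{HLOWZ,XZ}. As noted in
\cite{WW}, the general case has been open even for shrinkers with bounded
curvature and $\Ric\ge0$.

We show that the conjecture is false, even under these two assumptions.

\begin{theorem}\label{main}
For every $\eta>0$ there is $n_0$ with the following property. For each
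$n\ge n_0$ there is a complete gradient Ricci shrinker $(M^n,g,f)$ of bounded
curvature such that
\[
\Ric+\nabla^2f=\frac12g,\qquad R\equiv\frac{n-3}2,\qquad
0\le\Ric\le\Bigl(\frac12+\eta\Bigr)g,
\]
and which is not rigid.
\end{theorem}

\begin{remark}
The pinching $0\le\Ric\le\frac12g$ forces rigidity, by a theorem of Naber and
Petersen--Wylie; see \cite[Theorem~1.4]{HLOWZ}. Thus one cannot take $\eta=0$.
\end{remark}

\begin{remark}
The dimension $n_0$ is very large, and we do not estimate it. The smallest
dimension in which the conjecture fails remains unknown.
\end{remark}

Constant scalar curvature is an overdetermined condition, so it is not enough to
perturb an approximate solution. We first solve exactly the more flexible system
\begin{equation}\label{coupled}
\Ric+\nabla^2f=\lambda g+\sum_ic_i\,\Phi_i^*g_S,\qquad
\Delta_f\Phi_i=-\mu_i\Phi_i.
\end{equation}
Here $\Delta_f=\Delta-\nabla_{\nabla f}$, and the $\Phi_i$ are maps to unit
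spheres with round metric $g_S$. We then realize each target sphere as a family
of metrics on a closed fibre, in such a way that \eqref{coupled} becomes the
soliton equation on the total space. The eigenvalues $\mu_i$ are large, so the
fibre must be close to a very unstable Einstein manifold.

Several ingredients are classical. The system \eqref{coupled} describes special
solitons of the Ricci flow coupled with the harmonic map flow \cite{Mu}. Such
couplings, with nonpositively curved targets, arise from torus fibres in Lott's
work \cite{Lo}. We use the Einstein equations of flag manifolds \cite{Ar}, torus
bundles as in Wang--Ziller \cite{WZ}, the convexity of eigenmap data as in
do~Carmo--Wallach \cite{DW}, and Nash's spirals \cite{Na}.

The paper has five further sections. Section~2 constructs the unstable Einstein
metrics, and Section~3 builds the fibres from them. Section~4, which is
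independent of these two, solves \eqref{coupled}. Theorem~\ref{main} is proved
in Section~5, and Section~6 gives some consequences.

\section{Unstable Einstein metrics on flag manifolds}

Consider finitely many \emph{blocks} $k$, with \emph{sizes} $n_k>0$ and
\emph{lengths} $x_{kl}=x_{lk}>0$ for $k\ne l$. Put
\begin{equation}\label{rho}
\rho_{kl}=n_k+n_l+\sum_{p\ne k,l}n_p\,
\frac{x_{kl}^2-(x_{kp}-x_{lp})^2}{2x_{kp}x_{lp}} .
\end{equation}
For integer sizes, this is the Ricci tensor of the invariant metric $x$ on
$U(\sum n_k)/\prod U(n_k)$, both being written relative to $-\tr(XY)$. We allow
real sizes and call $\rho=x$ the Einstein equation. It is invariant under
simultaneous scaling of sizes and lengths. We also write
$(\Delta d)_k=\sum_{l\ne k}n_l(d_k-d_l)/x_{kl}$. This operator is nonnegative.

A \emph{probe} is an additional block $\alpha$ of size zero whose lengths
$a_k=x_{\alpha k}$ satisfy $\rho_{\alpha k}=a_k$. Its \emph{mass operator} is
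\[
\cM=-2\,\frac{\partial(\rho_{\alpha k}/a_k)}{\partial\log a_l}.
\]
It is self-adjoint for $|\phi|^2=\sum n_k\phi_k^2$ and conjugate to $2-2J$,
where $J=\partial\rho_{\alpha k}/\partial a_l$. The matrix $J$ is self-adjoint
for the weights $m_k=n_k/a_k^2$, with quadratic form
\begin{equation}\label{form}
\sum_km_kd_k(Jd)_k=\sum_{k<l}\frac{n_kn_l}{a_ka_lx_{kl}}
\Bigl(d_k^2+d_l^2-d_kd_l\frac{a_k^2+a_l^2-x_{kl}^2}{a_ka_l}\Bigr).
\end{equation}

Let $k\mapsto\bar k$ be a size-preserving involution with one fixed block. Its
other orbits are called \emph{pairs}. A \emph{tower} is an invariant solution of
the Einstein equation, nondegenerate among invariant metrics, together with an
invariant probe such that:
\begin{enumerate}
\item $\cM$ is negative definite on even vectors;
\item the largest eigenvalue $\mu$ of $\cM$, called the \emph{mass}, is simple
and greater than $2$, and its (odd) eigenvector is nonzero on every pair;
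\item $x_{kl}\ne x_{k\bar l}$ whenever $k$ and $l$ lie in different pairs.
\end{enumerate}
Towers persist under small changes of the sizes.

\begin{proposition}\label{towers}
The masses of towers with integer sizes and at least four pairs are dense in
$(2,\infty)$.
\end{proposition}

The first step is to pass the value $2$, which is attained by K\"ahler--Einstein
metrics.

\begin{lemma}\label{seed}
For some $\delta>0$, every number in $(2,2+\delta)$ is the mass of a tower.
\end{lemma}

\begin{proof}
Place the blocks on a line as consecutive intervals of lengths $2n_k$, with
$\alpha$ at a common endpoint. The distances between midpoints solve the
Einstein and probe equations. This is the K\"ahler--Einstein metric. By
\eqref{form}, $J\ge0$, and its kernel is spanned by the \emph{sign vector},
equal to $1$ on one side of $\alpha$ and to $-1$ on the other.

Given a variation $\dot x$ and three blocks, let $e$ be the variation of the
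longest side minus those of the other two. Let $\hat e$ be $e$ divided by the
product of the three sides. If $\sigma x_{kl}^2$ is added to $\rho_{kl}$, the
linearized Einstein and probe equations are
\begin{equation}\label{lin}
\frac{\dot x_{kl}}{x_{kl}^2}=\sigma+\sum_p\pm n_p\,\hat e_{klp},
\end{equation}
with the plus sign when $p$ lies between $k$ and $l$. We consider only
variations invariant under reflection in $\alpha$, which is placed at $0$.

\emph{Four blocks.} Take blocks $i=1,\dots,4$ of size $1$, at
$(p_i)=(3,1,-1,-3)$, and let $\sigma=-1$. The Einstein part of \eqref{lin}
reduces to
\[
\tfrac{22}3e_{124}-6e_{123}=128,\qquad -2e_{124}+6e_{123}=64 .
\]
Its unique solution is
\begin{equation}\label{four}
\dot x_{12}=-\tfrac{38}3,\quad \dot x_{23}=-\tfrac{46}3,\quad
\dot x_{13}=-\tfrac{16}3,\quad \dot x_{14}=18,\qquad
\sum_{i<k}\dot x_{ik}=-\tfrac{100}3 .
\end{equation}
The probe part is
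\begin{equation}\label{fourprobe}
(J-1)\begin{pmatrix}\dot a_1\\ \dot a_2\end{pmatrix}
=\frac1{12}\begin{pmatrix}19&-9\\-1&3\end{pmatrix}
\begin{pmatrix}\dot a_1\\ \dot a_2\end{pmatrix}
=-\begin{pmatrix}11\\5\end{pmatrix}.
\end{equation}
Hence $\dot a_1=-\frac{39}2$ and $\dot a_2=-\frac{53}2$, and all of
\begin{equation}\label{defects}
e_{\alpha12}=\tfrac{59}3,\qquad e_{\alpha23}=\tfrac{113}3,\qquad
e_{\alpha13}=\tfrac{122}3,\qquad e_{\alpha14}=57
\end{equation}
are positive. On odd vectors, $\Delta$ has eigenvalues $1$ and $\frac{11}6$, and
$\Delta p=p$.

\emph{Six blocks.} Add blocks $A,\bar A$ of size $h-4$ at $h,-h$. Write
$y_i=\dot x_{Ai}$ and $z=\dot x_{A\bar A}$, so that
\[
\hat e_{Aik}=\frac{y_k-y_i-\dot x_{ik}}{(h-p_i)(h-p_k)x_{ik}}\quad(i<k),\qquad
\hat e_{Ai\bar A}=\frac{z-y_i-y_{\bar\imath}}{2h(h^2-p_i^2)} .
\]
Denote by $E_{ik},E_i,E_0$ the equations \eqref{lin} for
$\dot x_{ik},y_i,z$. Take nonzero solutions along a sequence $h\to\infty$,
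normalized so that
\[
(h\dot x_{ik},\,y,\,hz,\,h^3\sigma)\longrightarrow(F_{ik},\,u+v,\,Z,\,S)\ne0,
\]
with $u$ even and $v$ odd. We obtain the following limits.
\begin{itemize}
\item The equations $h^2E_i$ give $\Delta u=0$ and $\Delta v=v$ for the
four-block operator. Thus $u$ is constant and $v=-\theta p$.
\item The equations $hE_{ik}$ give the four-block system with $\sigma=-2\theta$.
Thus $F$ is $2\theta$ times \eqref{four}.
\item In $h^3\sum p_iE_i$ the terms of order $h$ cancel, since
$\sum_{i<k}(y_i-y_k)=\sum p_iy_i$. The limit is
$40u=\sum_{i<k}F_{ik}$, so $u=-5\theta/3$.
\item The equation $h^3E_0$ gives $Z/4=S-4u$, and $h^3(\sum E_i-4E_0)$ gives
$Z=40\theta$.
\end{itemize}
Hence $S=10\theta/3$, and $S=0$ would force the limit to vanish. So the Einstein
metric is nondegenerate for large $h$, and $\theta>0$ when $\sigma>0$.

In the variables $(\dot a_A,h\dot a_1,h\dot a_2)$, the even part of $J-1$ tends
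to the direct sum of $\sum|p_i|^{-1}$ and the matrix in \eqref{fourprobe}. Its
eigenvalues are therefore positive for large $h$. The probe equations give
$\dot a_A\to u$, and $h\dot a_i$ tends to $2\theta$ times the four-block
solution. Thus $he_{\alpha ik}$ tends to $2\theta$ times \eqref{defects}.
Moreover $e_{\alpha Ai}+e_{\alpha\bar Ai}\to2\theta|p_i|$, $hm_A\to1$ and
$h\sigma\to0$. Consequently, for large $h$ and $\sigma>0$,
\begin{equation}\label{gain}
\sum_{k<l}m_km_le_{\alpha kl}>\sigma\sum_k\frac{n_k}{a_k}.
\end{equation}
The even eigenvalues of the six-block operator $\Delta$ tend to $0$ or to
numbers at least $2$. Fix $h$ so large that none of them equals $1$ and all the
preceding conclusions hold.

\emph{Seven blocks.} Add a fixed block $0$ of size $1/\beta$, with
$x_{0k}=1/\beta+d_k$. The equations are analytic at $\beta=0$. There the
equations for the $d_k$ become $d_k=\sum_{l\ne0}n_l+(\Delta d)_k$, and similarly
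for $d_\alpha$. Their constant solution is nondegenerate, and the new eigenvalue
of $J$ is $\sum n_k/a_k>1$. The implicit function theorem gives solutions for
small $\beta>0$.

The block $0$ adds $\frac12\beta x_{kl}^2+O(\beta^2)$ to the other $\rho_{kl}$,
so \eqref{lin} applies with $\sigma=\beta/2$. On the sign vector, extended by
zero, the form \eqref{form} equals
\[
-2\sum_{k<l}m_km_le_{\alpha kl}+2\sigma\sum_k\frac{n_k}{a_k}+O(\beta^2).
\]
This is negative by \eqref{gain}. The mass is therefore greater than $2$, and it
tends to $2$ as $\beta\to0$. The other conditions hold by continuity.
\end{proof}

We shall use the following limit twice. Multiply the sizes and lengths of a
tower by $\epsilon^{-2}$. Insert blocks $i$ of fixed sizes at the position of
the probe, with
\[
x_{ki}=\epsilon^{-2}a_k\exp(\epsilon\phi_{ki}).
\]
Allow the lengths within the tower to change by factors
$\exp(\epsilon\zeta_{kl})$. For the lengths $x_{kl}$ and $x_{ki}$, divide the
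equation $\rho/x-1=0$ by $\epsilon$. The system is then analytic at
$\epsilon=0$. There nondegeneracy gives $\zeta=0$, and the remaining equations
are
\begin{equation}\label{insert}
\cM\phi_i=2\sum_{i'}\frac{n_{i'}(\phi_i-\phi_{i'})}{x_{ii'}},\qquad
\rho^{\rm in}_{ii'}-\frac12|\phi_i-\phi_{i'}|^2=x_{ii'}.
\end{equation}
Here $\phi_i=(\phi_{ki})_k$, and $\rho^{\rm in}$ is computed from the inserted
blocks alone.

\begin{proof}[Proof of Proposition~\ref{towers}]
Into a tower of mass $\mu$ insert a pair $i,\bar\imath$ of blocks of size $1$,
with $x_{i\bar\imath}=w$. Then \eqref{insert} has the invariant solution
\[
w=\frac4\mu,\qquad \phi_i=-\phi_{\bar\imath}=\phi,\qquad \cM\phi=\mu\phi,\qquad
|\phi|^2=1-\frac w2 .
\]
It is nondegenerate by (1) and (2). For a new probe take $\phi_\alpha=0$ and
$x_{\alpha i}=x_{\alpha\bar\imath}=w/\xi$. Its equation reduces to
\[
w=\frac{2\xi(3-\xi)}{4-\xi}.
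\]
This has a unique solution $\xi\in(2,3)$, and $\xi\to2$ as $\mu\to2$.

Now linearize the probe equations at $\epsilon=0$. The new mass operator has the
negative block $\cM-\mu\xi$ in the variables $\phi_\alpha$. Its entries on the
new even and odd directions are $2-\xi^2/w<0$ and $2+(\xi^2-4)/w$. The only
coupling is between $\phi$ and the new odd direction, where the matrix is
\[
\begin{pmatrix}\mu(1-\xi)&-2\sqrt2\,|\phi|\xi/w\\
-2\sqrt2\,|\phi|\xi/w&2+(\xi^2-4)/w\end{pmatrix}.
\]
Its positive eigenvalue $\Theta(\mu)$ is continuous in $\mu$ and tends to $2$ as
$\mu\to2$. Also
\[
\Theta(\mu)-\mu\ge\frac{2w+\xi^2-8}{w}
=\frac{(\xi-2)(16-2\xi-\xi^2)}{w(4-\xi)}>0 .
\]
Since $\phi$ is nonzero on every pair, (1)--(3) hold for small $\epsilon>0$. We
obtain towers with one more pair whose masses tend to $\Theta(\mu)$. The
iterated images under $\Theta$ of the interval in Lemma~\ref{seed} cover
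$(2,\infty)$. Finally, approximate the sizes by rational numbers and clear
denominators.
\end{proof}

\section{An exact lifting theorem}

\begin{theorem}\label{lift}
Let $\lambda,\mu>0$ be rational, let $N\ge2$, and let $\eta>0$. There are a
closed connected manifold $F$, a rational number $c\in(0,\eta)$, and a smooth
family of metrics $g_X$ on $F$, $X\in S^{N-1}$, with the following properties.
The $g_X$ have the same volume form, and $|\partial_Xg_X|\le\eta$. If $(B,g)$ is
Riemannian, $f\in C^\infty(B)$, and $\Phi:B\to S^{N-1}$ satisfies
$\Delta_f\Phi=-\mu\Phi$, then the metric $\hat g=g+g_{\Phi}$ on $B\times F$
satisfies
\begin{equation}\label{lifteq}
\Ric_{\hat g}+\hat\nabla^2f-\lambda\hat g
=\Ric_g+\nabla^2f-\lambda g-c\,\Phi^*g_S .
\end{equation}
\end{theorem}

By scaling we take $\lambda=1$. Write $dg_\Phi$ for the derivative along $B$.
When the fibre volume form is constant, the Riemannian submersion formulas
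\cite[Chapter~9]{Be} show that \eqref{lifteq} is equivalent to
\begin{equation}\label{three}
\begin{gathered}
\Ric_{g_\Phi}=g_\Phi+\tfrac12g_\Phi\dv_f(g_\Phi^{-1}dg_\Phi),\qquad
\dv_F(dg_\Phi)=0,\\
\tfrac14\tr(g_\Phi^{-1}dg_\Phi\,g_\Phi^{-1}dg_\Phi)=c\,\Phi^*g_S .
\end{gathered}
\end{equation}
These are the vertical, mixed and horizontal components. The next lemma will
give the mixed equation.

\begin{lemma}\label{cliff}
There are $j$ and $\delta>0$, depending only on $N$, with the following
property. Given numbers $w_b$, $1\le b\le j^2-1$, with $|w_b-1|<\delta$, there
are mutually orthogonal traceless Hermitian $j\times j$ matrices $P_b(X)$,
$X\in S^{N-1}$, such that
\[
P_b^2=1,\qquad \sum_bw_bP_b\,dP_b=0 .
\]
For $b$ in a fixed nonempty set of \emph{active} indices, $P_b$ is linear in
$X$. The other $P_b$ are constant.
\end{lemma}

\begin{proof}
Let $O(X)$ be a faithful representation of the Clifford algebra by real
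symmetric matrices on $\R^m$, $m\ge5$, with $O(X)^2=|X|^2$. Recall that a Pauli
string is a tensor product of Pauli matrices and identity matrices. Choose
anticommuting Pauli strings $\gamma_1,\dots,\gamma_m$ and distinct diagonal
Pauli strings $Z_\nu$. Put $\gamma(v)=\sum v_i\gamma_i$. For $R_\nu\in O(m)$
define the active matrices by
\[
P_{\nu,i}(X)=\gamma(R_\nu O(X)e_i)\otimes Z_\nu .
\]
The constant matrices are the remaining nonidentity Pauli strings. The required
identity becomes $\sum_\nu R_\nu A_\nu R_\nu^{-1}=0$, where
\[
A_\nu:\Lambda^2\R^N\to\mathfrak{so}(m),\qquad
A_\nu(X\wedge Y)=\sum_iw_{\nu,i}\,O(X)e_i\wedge O(Y)e_i .
\]

When all weights equal $1$, each $A_\nu$ is the injective map
$A(X\wedge Y)=[O(X),O(Y)]$. Since $\mathfrak{so}(m)$ is absolutely irreducible
and has no centre, the tangent spaces of the conjugation orbit of $A$ span
$\operatorname{Hom}(\Lambda^2\R^N,\mathfrak{so}(m))$. Choose finitely many $R$
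whose tangent spaces already span. Let $(R_\nu)$ list their products $DR$ with
all diagonal sign matrices $D$. This is a regular zero of the sum, so it
persists for nearby weights.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lift}]
\emph{Step 1: the equations.} For each index $b$ we shall choose the blocks of a
tower, and we shall add further fixed blocks. All sizes will be large integers.
There is one more block $\alpha$, of size $j$. An \emph{orbit} is a pair, a
fixed block, or $\alpha$. Let
\[
F_0=SU\Bigl(j+\sum n_k\Bigr)\Big/
\Bigl(\prod_{\rm pairs}S(U(n_k)\times U(n_{\bar k}))
\times\prod_{\rm fixed}SU(n_k)\Bigr).
\]
Its tangent space is the sum of the modules
$\mathfrak m_{kl}=\operatorname{Hom}(\mathbb C^{n_k},\mathbb C^{n_l})$ and
$\mathfrak m_k=\operatorname{Hom}(\mathbb C^{n_k},\mathbb C^j)$, of
$\mathfrak{su}(j)$, and of an abelian algebra $\mathfrak t$. For an orbit $o$,
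let $p_o$ be $\sqrt{-1}$ times the projection onto $o$, divided by its rank. The
differences $p_o-p_{o'}$ span $\mathfrak t$ and define its rational structure.
We write $p_k=p_o$ for $k\in o$.

We make these summands orthogonal. Relative to $-\tr(XY)$, the metric is
$x_{kl}$ on $\mathfrak m_{kl}$, $\gamma$ on $\mathfrak{su}(j)$, and
\[
G_k=g_k(1+t_kP_b)
\]
on $\mathfrak m_k$, where $k$ belongs to the tower $b$. The $x_{kl}$ and $g_k$
are invariant under the involution of each tower separately. The $t_k$ are odd,
and vanish on fixed blocks. The metric on $\mathfrak t$ is given by
$Q_{oo'}=|p_o-p_{o'}|^2$. These numbers may be the squared edge lengths of any
nondegenerate simplex.

Put $H_k=G_k^{-1}$ and $C(M)=\tr M-M/j$. The formula for the Ricci tensor of a
homogeneous space \cite[Corollary~7.38]{Be} gives, on $\mathfrak m_{kl}$ and
$\mathfrak m_k$ respectively,
\begin{align}
r_{kl}&=\rho_{kl}+j+\tfrac12\tr\bigl(x_{kl}^2H_kH_l-G_kH_l-G_lH_k\bigr)
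-\frac{Q_{kl}}{2x_{kl}},\label{rkl}\\
r_k&=n_k+j+\sum_{l\ne k}n_l\Bigl(1+\frac{G_kH_lG_k-x_{kl}^2H_l-G_l}{2x_{kl}}\Bigr)
\label{rk}\\
&\qquad-\frac\gamma2C(H_k)-\frac{C(G_k)-G_kC(H_k)G_k}{2\gamma}
-\frac{Q_{\alpha k}}2H_k .\notag
\end{align}
Here $\rho$ is \eqref{rho} without $\alpha$. The $P_b$ are orthogonal, and terms
linear in the matrix of another tower cancel within each pair. Hence $r_{kl}$
does not depend on the choice of the $P_b$. Likewise $r_k$ is a combination of
$1$ and $P_b$ whose coefficients do not depend on that choice.

On $\sqrt{-1}z\in\mathfrak{su}(j)$ the Ricci form is
\[
\frac j2\tr z^2+\sum_kn_k\Bigl(\frac{\gamma^2}2\tr(zH_kzH_k)
-\tr(zG_kzH_k)+\tr z^2\Bigr).
\]
Set $S_k=t_k^2/(1-t_k^2)$ and $h_k=1/(g_k(1-t_k^2))$. We impose, for every tower
$b$ and a common number $W$,
\begin{equation}\label{weight}
\sum_{k\in b}n_k\bigl(S_k+\tfrac12\gamma^2h_k^2t_k^2\bigr)=W .
\end{equation}
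Since $\sum_bP_bzP_b=-z$, the Ricci tensor on $\mathfrak{su}(j)$ is then the
scalar
\[
r_\alpha=\frac j2+\sum_kn_k\bigl(\tfrac12\gamma^2h_k^2-S_k\bigr)-W .
\]
The terms mixing $\mathfrak{su}(j)$ and $\mathfrak t$ cancel within each pair,
because $p_k=p_{\bar k}$. On $\mathfrak t$ the Ricci endomorphism is
\[
\mathcal S=\sum_{k<l}\frac{n_kn_l}{2x_{kl}^2}(p_k-p_l)^{\otimes2}
+\sum_k\frac{n_k}2\tr(H_k^2)\,(p_\alpha-p_k)^{\otimes2}.
\]
The isotropy group allows no other components.

Let $\mu_b=\mu$ for active $b$, and $\mu_b=0$ otherwise. We want \eqref{weight},
$\mathcal S<1$, and
\begin{equation}\label{want}
r_{kl}=x_{kl},\qquad
r_k=G_k\Bigl(1-\frac{\mu_bt_k}{2(1-t_k^2)}P_b\Bigr),\qquad r_\alpha=\gamma .
\end{equation}
Multiply the first equation by $x_{kl}$ and the second by $G_k$. Each $Q_{oo'}$
is then determined, as a rational function of the other variables, by one scalar
equation. After the $Q_{oo'}$ are eliminated, the \emph{residual equations} are:
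\begin{enumerate}
\item[(a)] the equation for $x_{k\bar k}$, for each pair;
\item[(b)] the difference of the equations for $x_{kl}$ and $x_{k\bar l}$, for
any two pairs of one tower;
\item[(c)] the $P_b$-component of the equation for $G_k$, for each pair;
\item[(d)] the equation for $\gamma$;
\item[(e)] the equations \eqref{weight}.
\end{enumerate}
Write $t_k=\sqrt W\tau_k$, and divide (c) by $\sqrt W$ and (e) by $W$. The
system is then analytic at $W=0$. Call a solution \emph{good} if the
differential of the system at fixed $W$ is onto, the $Q_{oo'}$ define a
nondegenerate simplex, $\mathcal S<1$, $\tau_k\ne0$ on pairs, and
$x_{kl}\ne x_{k\bar l}$ in (b). These are open conditions.

\emph{Step 2: a good solution with $W=0$.} Start with $\alpha$ alone and
$\gamma=j/2$. We use two operations which preserve goodness.

The first adds a fixed block $0$ of size $n\to\infty$, with all its lengths
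equal to one number $x$. If $n'$ is the previous total size, the new equations
give
\[
Q_{0o}=2x(n+n'-x)-c_o,
\]
where $c_o$ depends only on the old variables. Choose $x\sim n$ so that the
first term is a large constant independent of $n$. The enlarged simplex is then
nondegenerate. The residual equations change by $O(1/n)$ in $C^1$, and the new
terms of $\mathcal S$ are $O(1/n)$. So we obtain a good solution by moving only
old variables. By varying $x$ we obtain a curve of good solutions. Along this
curve the quantity
\[
\nu=\frac{2j}\gamma+2\sum_k\frac{n_k}{g_k}>2
\]
is nonconstant, since $d\nu/d\log x=-2+O(1/n)$.

The second operation follows the first and adds the tower $b$. By
Proposition~\ref{towers}, we may move along the curve until $\nu+\mu_b$ is the
mass of a tower with integer sizes and at least four pairs. Scale this tower by
an integer $\epsilon^{-2}\to\infty$, and insert all previous blocks, including
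$\alpha$, as in \eqref{insert}. Prescribe the new $Q_{oo'}$ by extending the old
simplex, with the new vertices close to one another. The new terms of
$\mathcal S$ are then small, uniformly for small $\epsilon$.

At $\epsilon=0$ the terms containing the new $Q_{oo'}$ disappear. The vectors
$\phi_i$ are now even, so the first equation of \eqref{insert} has the
nondegenerate solution $\phi=0$, by condition (1) and $\Delta\ge0$. The old
equations change only by terms quadratic in $\phi$. On the new tower put
$\tau=\epsilon\psi$. By \eqref{rk}, the new equations (c) and (e) become
\[
\cM\psi=(\nu+\mu_b)\psi,\qquad |\psi|^2=1,
\]
where $\nu$ is computed from the old blocks. The eigenvalue is simple, and $\nu$
is a parameter along the old curve of solutions. The differential of the full
system is therefore onto. The implicit function theorem gives a good solution
for small $\epsilon$.

Repeat these operations until all towers are present. The number
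$\sum_{k\in b}n_k\tau_k^2$ tends to $1$ when the tower $b$ is added, and later
changes are arbitrarily small. So we may keep all these numbers within
$\delta/2$ of $1$.

\emph{Step 3: a rational solution.} Let $\mathcal O$ be the set of orbits
constructed so far. Using the first operation, add
$\dim\operatorname{Sym}^2\R^{\mathcal O}$ groups of four fixed blocks each,
moving only variables that were present before this step. For a block $l$ in the
group $\iota$, write its length to $o\in\mathcal O$ as
$1/(\theta_lu^\iota_o)$. At first all $u^\iota_o$ equal $1$. Perturb the vectors
$u^\iota$ to rational vectors such that the $u^\iota\otimes u^\iota$ form a
basis of $\operatorname{Sym}^2\R^{\mathcal O}$. Perturb $W$ to a small positive
rational number. A good solution persists.

The residual equations depend on the $\theta_l$ only through
$\beta_\iota=\sum_{l\in\iota}n_l\theta_l^2$, and (e) does not involve them. Each
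equation in (a)--(d) belongs to a different unordered couple $\{o,o'\}$, where
$o=o'$ is allowed. It is affine in $\sum_\iota\beta_\iota u^\iota_ou^\iota_{o'}$.
Up to positive factors, the coefficients are
\[
x_{k\bar k}^3,\qquad x_{kl}^3-x_{k\bar l}^3,\qquad g_k^3(3t_k+t_k^3),\qquad
\gamma^2,
\]
and none is zero. Thus (a)--(d) form a linear system of full row rank for
$\beta$.

By the Hasse--Minkowski theorem, a positive definite rational quadratic form in
at least four variables represents every positive rational number. The rational
representations are dense in the real ones. We now make arbitrarily small
changes, in the following order. Make $\gamma$ and the $t_k$ rational. For each
tower solve (e) rationally; it is such a quadratic equation in the $1/g_k$. Make
all other variables rational, except for the $\theta_l$. Solve (a)--(d) for
rational $\beta$. Finally represent each $\beta_\iota$ by rational $\theta_l$.
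Then the metric on $\mathfrak t$ and $\mathcal S$ are rational as well.

\emph{Step 4: the torus directions.} By diagonalization and Lagrange's four
square theorem,
\[
2(1-\mathcal S)=\sum_iv_i\otimes v_i
\]
with finitely many rational $v_i\in\mathfrak t$. Let $S^2_i$ be the sphere of
curvature $1+\frac12|v_i|^2$, with area form $\omega_i$. A torus with Lie
algebra $\mathfrak t$ acts freely and isometrically on $F_0$ from the right.
Divide the torus and $F_0$ by a finite subgroup so that the periods of
$\sum v_i\omega_i$ become integral. This form is then the curvature of a
principal bundle over $\prod S_i^2$. Let $F$ be the associated bundle with fibre
$F_0$, with the connection metric.

The curvature form is parallel and the fibres are totally geodesic. The
submersion formulas give Ricci curvature $1$ on each $S_i^2$ and no mixed terms.
They add $\frac12\sum v_i\otimes v_i$ to $\mathcal S$ and leave the other
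vertical components unchanged. So the Ricci tensor of $F$ equals the metric,
except on the $\mathfrak m_k$, where it is given by \eqref{want}.

\emph{Step 5: conclusion.} Apply Lemma~\ref{cliff} with
$w_b=W^{-1}\sum_{k\in b}n_kS_k$, and let $g_X$ be the metric defined by the
$P_b(X)$. Its volume form is independent of $X$. Along $\Phi$ we have
$\Delta_fP_b=-\mu_bP_b$ and $\dv_f(P_b\,dP_b)=0$. Moreover
\[
G_k^{-1}dG_k=\frac{t_k}{1-t_k^2}\,dP_b-S_kP_b\,dP_b .
\]
The first equation of \eqref{three} is therefore \eqref{want}.

The divergence of an invariant symmetric tensor $h$ on $F_0$ is, up to sign, the
invariant form $Z\mapsto\tr(g^{-1}h\circ\operatorname{ad}Z)$. For $h=dg_\Phi$ it
vanishes on $\mathfrak t$. On $\mathfrak{su}(j)$ it is a multiple of the pairing
with $\sum w_bP_b\,dP_b=0$. Passing to $F$ does not change the divergence of a
vertical tensor. This proves the second equation. The third holds with
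\[
c=\frac j2\sum_{b\ \rm active}\ \sum_{k\in b}n_kS_k\in\Q .
\]
Both $c$ and $\partial_Xg_X$ are small when $W$ is small.
\end{proof}

\section{A solution of the coupled system}

\begin{theorem}\label{base}
Let $\eta>0$. There are a closed connected manifold $Y$, a complete metric
$g=dr^2+g_r$ on $B=\R^3\times Y$, where $r=|x|$ on $\R^3$, and finitely many
maps $\Phi_i$, which solve \eqref{coupled} with $f=\lambda r^2/2$. The numbers
$\lambda,c_i,\mu_i$ are positive and rational, and $\mu_i>2\lambda$. The
operator $L=\frac12g_r^{-1}\partial_rg_r$ satisfies, for $r>0$,
\[
\tr L=\frac2r,\qquad rL=1-\varrho\ \text{ on }TS^2,\qquad
|rL|<\eta\ \text{ on }TY,
\]
where $0<\varrho(r)<\eta$. At infinity, the maps $\Phi_i$, the metrics on $Y$,
and $r^{-2}$ times the metrics on $S^2$ extend smoothly and nondegenerately in
the variable $1/r$.
\end{theorem}

For any metric $dr^2+g_r$ with $\tr L=2/r$, and for $f=\lambda r^2/2$, put
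$T_g=\Ric+\nabla^2f-\lambda g$. In our examples its mixed radial components
vanish. The other components and the scalar curvature are
\begin{equation}\label{level}
\begin{gathered}
T_g=\Bigl(\frac2{r^2}-|L|^2\Bigr)dr^2+\Ric_{g_r}
-g_r\Bigl(\partial_rL+\Bigl(\frac2r-\lambda r\Bigr)L+\lambda\Bigr),\\
R_g=R_{g_r}-|L|^2 .
\end{gathered}
\end{equation}
The Bianchi identity gives $\dv_fT_g=\frac12dR_g=\frac12d\tr T_g$.

The \emph{stress} of a vector-valued function $\Psi$ is
$T(\Psi)=\operatorname{Re}\langle d\Psi,d\Psi\rangle$. A finite family of
eigenfunctions of $\Delta_f$ with nonnegative weights is \emph{balanced} if, for
each eigenvalue, the weighted sum of the $|\Psi|^2$ is constant. Its stress is
the weighted sum of the $T(\Psi)$. This tensor has constant trace and
$\dv_fT=0$. To solve \eqref{coupled} is to write $T_g$ as the stress of a
balanced family.

\subsection*{Two algebraic lemmas}
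Put $s=r^2=\tan\theta$. We regard rational functions of $s$ as functions on the
circle $\R\cup\{\infty\}$, and a prime denotes $d/d\theta$. Fix a positive
polynomial $w\in\Q[s]$ divisible by $1+s^2$, and let
\[
\cP_D=\{p/w^D:p\in\R[s],\ \deg p\le D\deg w\},\qquad \cR=\bigcup_D\cP_D .
\]
The ring $\cR$ is dense in the smooth functions on the circle, and
$\cP_D'\subset\cP_{D+1}$. Put
\[
\chi=\frac s{1+s^2},\qquad \varpi=\frac s{(1+s^2)^2},\qquad
\text{so that}\quad(\partial_r\phi)^2=4\varpi\phi'^2 .
\]
Let $\Omega$ be the set of $(Z,K)\in\cR^2$ with $Z>0$ and $K>((\sqrt Z)')^2$ on
the circle.

\begin{lemma}\label{nash}
Let $(Z,K)\in\Omega$. For all large $D$ there is a vector $\phi$ whose entries
span $\cP_D$, with $|\phi|^2=Z$ and $|\phi'|^2=K$. If $Z$ and $K$ are defined
over $\Q$, then $\phi$ may be defined over $\Q$.
\end{lemma}

\begin{proof}
The pair $(|\phi|^2,|\phi'|^2)$ is linear in the Gram matrix of the coefficients
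of $\phi$. The entries span $\cP_D$ exactly when this matrix is positive
definite. So the last assertion follows from the first.

A positive element of $\cR$ equals $|q|^2$, where $q\in\cR\otimes\mathbb C$ has
its zeros and poles in the lower half-plane. If the element is $C^2$-close to a
constant, then $q'$ is small, because $\arg q$ is the conjugate function of
$\log|q|$. Approximate $\sqrt{Z-\delta}$, for small $\delta>0$, by an element of
$\cR$, and factor the remainder in this way. This gives $\phi$ with $|\phi|^2=Z$
and $|\phi'|^2<K$. Hence every element of $\Omega$ has the form
\begin{equation}\label{short}
(|\phi|^2,\ |\phi'|^2+|q|^2).
\end{equation}

Consider the Blaschke products $\beta$ whose zeros are among the zeros of $w^D$
in the upper half-plane, counted with multiplicity. Their real and imaginary
parts span $\cP_D$. The pairs $(1,|\beta'|^2)$ lie in a finite-dimensional space
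$V$ independent of $D$, and we may assume that $(Z,K)\in V$. A neighbourhood of
$(Z,K)$ in $V$ lies in the convex hull of finitely many pairs \eqref{short},
with entries in some $\cP_D$. Subtract a small multiple of the Blaschke pairs
for this $D$, represent the difference, and add them back. We obtain
\eqref{short} with $\phi$ spanning $\cP_D$ and with the entries of $q$ in
$\cP_D\otimes\mathbb C$.

The vector $qe^{2ik\theta}/2k$, with $q$ written in real components, has the
pair
\[
(0,|q|^2)+(|q|^2,|q'|^2)/4k^2 .
\]
For large $k$, the second term can be removed from the positive definite Gram
matrix of $\phi$. So every element of $\Omega$ has a representation
\eqref{short} with $q=0$. Repeating the previous paragraph with such
representations proves the lemma.
\end{proof}

\begin{lemma}\label{koszul}
Let $d,D\ge1$, and let the entries of $\phi$ be a basis of $\cP_D$.
\begin{enumerate}
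\item Every vector with entries in $\cP_{D+d}$ equals $U\phi$ for a symmetric
matrix $U$ with entries in $\cP_d$.
\item Every $\cK\in\cP_d\otimes\cP_{2D}$ divisible by $(s-t)^2$ equals
$\phi(t)^TV(s)\phi(t)$ for a symmetric matrix $V$ with entries in $\cP_d$ and
$V\phi=0$.
\end{enumerate}
Both statements also hold over $\Q$.
\end{lemma}

\begin{proof}
Change the basis and clear denominators, so that $\phi_i=s^i$. The matrices may
have degree $\bar d=d\deg w$. For $0\le a\le\bar d$, the image in (1) contains
$s^{a+k}e_i+s^{a+i}e_k$. Assign to $s^le_i$ the gap $l-i$. Diagonal matrices give
all gaps in $[0,\bar d]$. Modulo the image, the choice $a=0$ reflects a negative
gap in $0$, and $a=\bar d$ reflects a gap greater than $\bar d$ in $\bar d$.
Finitely many reflections prove (1).

For (2), the symmetric product of $s^a(e_{i+1}-se_i)$ and $e_{k+1}-se_k$ gives
$(s-t)^2s^at^{i+k}$. These functions span the space in question.
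\end{proof}

On the unit sphere $S^3=SU(2)$, let $X_1,X_2,\xi$ be the standard left-invariant
orthonormal frame. A \emph{weight function} is a map $k\mapsto kv$, where $v$ is
a unit vector of weight $q$ in the representation of highest weight $\ell$. On
it, $\xi$ acts as $iq$ and $-X_1^2-X_2^2$ acts as $\ell(\ell+2)-q^2$. We use the
same name for tensor products of such functions on a product of spheres. Their
stresses span the left-invariant symmetric tensors which are invariant under the
Hopf circles. Summing over all weights of a representation gives a bi-invariant
stress. Hence the product metric is an interior point of the cone generated by
these stresses.

\subsection*{The principal metric}
Let $y=s/(1+s)$. Choose $v\in\Q(s)$ without poles on the circle, with $v(0)=0$,
which is smoothly close to $y$ on $[0,\infty]$. Let $\delta,\lambda>0$ be small
rational numbers, and put $u=1+\delta v$. Choose $w$ so that
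$u^{\pm1}\in\cR$. On functions of $s$ we have
$\Delta_f=4s\partial_s^2+(6-2\lambda s)\partial_s$. Define the following
elements of $\cR$:
\[
\varrho=s\,\partial_s\log u,\qquad E=\frac{4\varrho(1-\varrho)}s,\qquad
\Sigma=1-\frac1u+\frac s{2u}\Delta_f\log u .
\]
The function $\varrho$ is small, and positive for $0<s<\infty$. Put
$\omega_1=\chi$ and $\omega_2=s\chi$. If $\phi$ represents $(Z_\tau,K_\tau)$ as
in Lemma~\ref{nash}, then $|\partial_r(\sqrt{\omega_\tau}\phi)|^2$ equals
\[
E_\tau=4\varpi\Bigl(\omega_\tau K_\tau+\frac12\omega_\tau'Z_\tau'
+\frac{\omega_\tau'^2}{4\omega_\tau}Z_\tau\Bigr).
\]

\begin{lemma}\label{slack}
There are $(Z_1,K_1),(Z_2,K_2)\in\Omega$ such that
$\omega_1Z_1+3\omega_2Z_2=\Sigma$, and $(E-E_1-E_2)/4\varpi$ is a positive
element of $\cR$.
\end{lemma}

\begin{proof}
As $v\to y$ and $\delta,\lambda\to0$, we have on $[0,\infty]$
\[
E/\delta\to4(1-y)^2,\qquad \Sigma/\delta\to4y(1-y)^2+y^2=z_1+3z_2,
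\]
where, with $a=y(1-y)$,
\[
z_1=4a(1-2a),\qquad z_2=\tfrac13y^2(5-12y+8y^2).
\]
The derivative of $y\sqrt{5-12y+8y^2}$ on $[0,1]$ is at most $3$ in absolute
value. Therefore
\[
(\partial_r\sqrt{z_1})^2+(\partial_r\sqrt{z_2})^2
\le(1-y)^2\Bigl(\frac{4(1-4a)^3}{1-2a}+12a\Bigr)\le4(1-y)^2(1-a).
\]
The slack $4a(1-y)^2$ is at least a positive multiple of $\varpi$.

Choose $Z_1/\delta$ close to $z_1/\chi$ on $[0,\infty]$, with $Z_1=(1+s^2)E$ at
$0$ and $\infty$. Define $Z_2$ by the required identity. Since
$\Sigma=E(0)s+O(s^2)$, the endpoint conditions make both $Z_2$ and
$(E-E_1-E_2)/4\varpi$ regular. Both are positive on $[0,\infty]$ if $K_\tau$ is
only slightly larger than $((\sqrt{Z_\tau})')^2$ there. On the remaining arc we
have $\chi<0$. So we obtain positivity on that arc by taking first $Z_1$, and
then $K_1$, large away from its endpoints. By density, all these choices can be
made in $\cR$.
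\end{proof}

Let $b>0$ be a small rational number and put $F=2(u-1)/s+2/(bu)+E$. For a large
rational $C$, Lemma~\ref{nash} gives vectors $p^0,p^1$ over $\Q$ with
$|(p^i)'|^2=1$ and $|p^i|^2=F/2+C-i\varpi$, for $i=0,1$. Let $\epsilon_0$ be
small, with $\epsilon_0$ and $\sqrt{1-\epsilon_0^2}$ rational, and put
$p=(\sqrt{1-\epsilon_0^2}\,p^0,\epsilon_0p^1)$. Take one sphere $S^3_a$ for each
entry of $p$, and one more sphere $S^3_0$. Let $g_p$ be obtained from the
product metric by replacing the coframe element $\xi^0$ with
$\xi^0+\epsilon_0\sum p_a\xi^a$. On $B_0=\R^3\times S^2\times\prod S^3$ put
\[
g_0=dr^2+\frac su\,g_{S^2}+bu\,g_{S^2}+\epsilon_0^2g_p .
\]
This metric is smooth and complete, and $\tr L=2/r$. The last factor has scalar
curvature $\text{const}-2|p|^2$ and contributes $2\epsilon_0^2\varpi$ to
$|L|^2$. By \eqref{level},
\[
R_{g_0}=F-2|p|^2-2\epsilon_0^2\varpi+\text{const}
\]
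is constant.

The tensor $T_0=T_{g_0}$ has radial component $E-2\epsilon_0^2\varpi$. On the
two $2$-spheres it equals $\Sigma g_{S^2}$ and $(1+O(b))g_{S^2}$. On the last
factor it is twice the product metric plus $O(\epsilon_0)$, with coefficients in
a fixed $\cP_D$.

Let $Y_0=1$. Let $Y_1,Y_2$ be the standard unit eigenmaps of degrees one and two
on the first $2$-sphere; their stresses are $g_{S^2}$ and $3g_{S^2}$. The part
of $T_0$ tangent to $S^2\times\prod S^3$ is a finite sum
$\sum_{\tau\ge3}Z_\tau T(Y_\tau)$. Here $Y_3$ is the identity map of $S^2$, the
other $Y_\tau$ are weight functions, and the $Z_\tau\in\cR$ are $C^1$-close to
positive constants. For $\tau\ge3$ we can therefore choose small constants
$K_\tau$ with $(Z_\tau,K_\tau)\in\Omega$. Put $\omega_\tau=1$ for $\tau\ne1,2$,
and define $(Z_0,K_0)$ by
\[
\sum_\tau\omega_\tau Z_\tau=\text{a large constant},\qquad
\sum_\tau E_\tau=E-2\epsilon_0^2\varpi .
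\]
By Lemma~\ref{slack}, $(Z_0,K_0)\in\Omega$ if first $b$ and then $\epsilon_0$
are small enough.

Lemma~\ref{nash} now gives smooth functions
$\sqrt{\omega_\tau}\,Y_\tau\otimes\phi_\tau$ on $B_0$ whose total squared norm is
constant and whose total stress is $T_0$. They are not yet eigenfunctions.
Instead,
\[
\Delta_f(\sqrt{\omega_\tau}\,Y_\tau\otimes\phi)
=\sqrt{\omega_\tau}\,Y_\tau\otimes\mathcal D_\tau\phi,
\]
where $\mathcal D_\tau$ is a differential operator in $\theta$ with coefficients
in $\cR$, defined over $\Q$. Fix a large $d$ with
$\mathcal D_\tau\cP_D\subset\cP_{D+d}$ for all $\tau$ and $D$. We next add
factors which supply matrix potentials with entries in $\cP_d$.

\subsection*{The auxiliary factors}
By Lemma~\ref{nash}, there are vectors $e^\pm$ over $\Q$, each spanning $\cP_d$,
with
\[
|e^\pm|^2=\tfrac12\mp\tfrac14\varpi,\qquad |(e^\pm)'|^2=\tfrac12 .
\]
Write $(e_a)=(e^+,e^-)$, and let $\pm_a$ be the sign belonging to $a$. Let $m$
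be a power of two. Let $\sigma_b$ be the nonidentity Pauli strings of size $m$,
and let $Z_b$ be the left-invariant field on $SU(m)$ defined by $i\sigma_b$. On
$G=SU(m)\times\prod_{a,b}S^3_{ab}$ consider the contravariant tensors
\begin{align*}
H_0&=\sum_bZ_b^2+\sum_{a,b}(X_1^2+X_2^2+\xi^2)_{ab},\\
H_1(s)&=\sum_{a,b}\pm_a(X_1^2+X_2^2)_{ab}
+\frac2Q\sum_{a,b}e_a(s)\,\xi_{ab}Z_b .
\end{align*}
Let $B=B_0\times G^I$. Let $g$ be $g_0$ plus the inverse of $\Lambda H_0+H_1(s)$
on each copy of $G$. The integers $m,Q,I,\Lambda$ will be chosen in this order.
The tensors $H_0$ and $H_1$ will also denote their sums over all copies, and the
corresponding differential operators.

Put $\epsilon=1/(Q\Lambda)$. Since $|e|=1$, on each copy $\Lambda H_0+H_1$ equals
\[
\Lambda\Bigl[(1-\epsilon^2)\sum Z_b^2+\sum(\xi_{ab}+\epsilon e_aZ_b)^2
+\sum(1\pm_a\Lambda^{-1})(X_1^2+X_2^2)_{ab}\Bigr].
\]
This is a connection metric over a fixed product of Berger spheres, so its
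volume form is independent of $s$. The commutator part of its curvature has
constant norm. Its contribution to $R_{g_r}-|L|^2$ is therefore
\[
\text{const}-\frac{2\epsilon^2(m^2-1)}{1-\epsilon^2}
\Bigl(\Lambda\sum_a(1\pm_a\Lambda^{-1})^2e_a^2+\varpi|e'|^2\Bigr).
\]
This is constant by the choice of $e^\pm$. Hence $R_g$ is constant.

The following transformations preserve $g$ and $f$: left translations and Hopf
circles on each copy, permutations of the copies, and the finite group of
automorphisms of each copy induced by the normalizer of the Pauli group. The
last group acts on the $Z_b$ and $\xi_{ab}$ by the same signed permutations of
$b$. It is transitive on the indices $b$, and conjugation by Pauli strings acts
on them by distinct nontrivial characters. We always average families and their
stresses over the finite symmetries.

An invariant tensor has no terms mixing different copies, or mixing a copy with
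$B_0$. Its $G^I$-part is determined by the \emph{coordinates}
\[
T(Z_b,Z_b),\quad \bigl(T(X_1,X_1)+T(X_2,X_2)\bigr)_{ab},\quad
T(\xi_{ab},\xi_{a'b}),\quad \tfrac2QT(\xi_{ab},Z_b),
\]
each summed over $b$ and over the copies. We use these coordinates to identify
invariant tensors for different $m,Q,I,\Lambda$. Define
\[
\kappa_T(t)=\langle H_0,T(t)\rangle,\qquad
\cK_T(s,t)=\langle H_1(s),T(t)\rangle .
\]
Then
\begin{equation}\label{adm}
\begin{aligned}
\tr_gT&=\tr_{g_0}T+\Lambda\kappa_T+\cK_T(s,s),\\
(\dv_fT)(\partial_r)&=(\dv_f^{g_0}T)(\partial_r)+r\,(\partial_1\cK_T)(s,s).
\end{aligned}
\end{equation}
Call $T$ \emph{admissible} if $\kappa_T$ and $\tr_gT$ are constant and
$(\dv_fT)(\partial_r)=0$. These conditions are linear and independent of
$m,Q,I,\Lambda$. The tensor $T_0$ is admissible. So is the Ricci tensor $\Ric_0$
of the bi-invariant metric $H_0^{-1}$ on $G^I$. Call an eigenfunction
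\emph{rational} if its eigenvalue, squared norm and averaged stress are defined
over $\Q$.

\begin{lemma}\label{realize}
Let $T$ be admissible, with coordinates in $\cR$. Suppose that its $B_0$-part is
$T_0+\varpi\zeta\,dr^2$, where $\zeta\in\cR$ is uniformly small. Let $m$ be
large, let $Q$ be sufficiently divisible, and then let $I$ be large. There is a
family, independent of $\Lambda$, which for every integer $\Lambda>1$ is a
balanced family of rational eigenfunctions with stress $T+\Ric_0$. Its
eigenvalues tend to infinity with $\Lambda$.
\end{lemma}

\begin{proof}
\emph{Stationary functions.} Let $Y_q$ be a weight function on $\prod S^3_{ab}$
with weights $q_{ab}$, and put
\[
U_q(s)=\frac2Q\sum_{a,b}q_{ab}e_a(s)\sigma_b .
\]
For $k\in SU(m)$ and $v\in\mathbb C^m$ we have
\begin{equation}\label{action}
-H_0(Y_q\otimes kv)=\kappa\,Y_q\otimes kv,\qquad
-H_1(Y_q\otimes kv)=Y_q\otimes k(\nu+U_q)v,
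\end{equation}
with integers $\kappa>0$ and $\nu$.

The following functions on one copy are eigenfunctions of both operators, with
eigenvalues independent of $s$. First, all the $Y_q$. Second, the functions
$Y_q\otimes kv$, where $q$ is supported on one diagonal $\sigma_b$, $U_q$ is
constant, and $v$ is a coordinate vector. Call tensor products of these over
different copies \emph{stationary}. Their two eigenvalues form their
\emph{type}. Types and stress coordinates add under such products.

The stationary stresses span the space $\mathcal N$ of invariant tensors on
$G^I$ whose pairing with $H_1(s)$ is independent of $s$. Each of them can be
completed to a multiple of $\Ric_0$ by adding others. Indeed, an eigenvector of
the opposite sign cancels the last coordinates, and we then sum over all
weights. So $\Ric_0$ is an interior point of the cone they generate. Its
coordinates are proportional to $I$. It is therefore enough to realize $T$
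modulo a constant element of $\mathcal N$, using a fixed number of copies.

\emph{The $B_0$-part.} Apply Lemma~\ref{nash} to all $(Z_\tau,K_\tau)$, with
$K_0$ replaced by $K_0+\zeta/4$. For $\tau=0$ use a degree $D$ so large that
$\cP_{2D}$ contains the coordinates of $T$ and all products
$\omega_\tau\phi_i\phi_j$ of entries with $\tau\ne0$. Write each Gram matrix as
a positive combination of Gram matrices of bases defined over $\Q$. For $\tau=0$
choose enough bases $\phi$ that the functions $|\phi|^2$ span $\cP_{2D}$.

For each basis $\phi$, Lemma~\ref{koszul} gives a symmetric $U$ over $\Q$ with
$U\phi=\mathcal D_\tau\phi$. Extend $\phi$ by zeros, and extend $U$ by a diagonal
block to a traceless $m\times m$ matrix. If $Q$ is sufficiently divisible, then
$U=U_q$ for integer weights $q$. By \eqref{action}, the function
\begin{equation}\label{Psi}
\Psi=\sqrt{\omega_\tau}\;Y_\tau\otimes Y_q\otimes k\phi(s)
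\end{equation}
satisfies $\Delta_f\Psi=-(\Lambda\kappa+\nu)\Psi$.

The pair $(\kappa,\nu)$ is also the type of a stationary function, namely $Y_q$
on one copy times $kv$ on another. Multiply each $\Psi$, on new copies, by these
stationary functions for all the other members. Then all members have the same
$(\kappa,\nu)$, and the family is balanced. Its stress $T_1$ is admissible and
agrees with $T$ on $B_0$. Up to a constant, $\cK_{T_1}(s,t)$ is the weighted sum
of the functions $\omega_\tau(t)\phi(t)^TU(s)\phi(t)$.

\emph{The kernel.} By \eqref{adm}, the function
$\cK_{T-T_1}\in\cP_d\otimes\cP_{2D}$ is a constant plus a multiple of $(s-t)^2$.
Take one member $(\phi,U)$ with $\tau=0$. By Lemma~\ref{koszul}, that multiple
equals $\sum\beta_i\phi(t)^TV_i(s)\phi(t)$, with $V_i$ over $\Q$ and
$V_i\phi=0$. Divide the weight of this member equally among the indices $i$.
Split the $i$th share between the potentials $U+lV_i$ and $U-lV_i$, with weights
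differing by $\beta_i/l$. For a large integer $l$ the weights are positive. Now
repeat the construction \eqref{Psi}, replacing $Q$ by a multiple if necessary.
The $B_0$-part is unchanged, and $\cK_{T-T_1}$ becomes constant.

\emph{The remaining coordinates.} Now $T-T_1$ takes values in $\mathcal N$, and
its pairings with $H_0$ and $H_1$ are constant. Stationary stresses are rational
and span $\mathcal N$. So, modulo a constant,
\[
T-T_1=\sum_i\eta_i(s)\bigl(T(W_i)-T(\widetilde W_i)\bigr),\qquad
\eta_i\in\cP_{2D},
\]
where $W_i$ and $\widetilde W_i$ are stationary functions of the same type.

Treat one $i$ at a time. Replace every member $\Psi$, of weight $c_\Psi$, by
$\Psi\otimes W_i^{\otimes l}$ and $\Psi\otimes\widetilde W_i^{\otimes l}$, using
new copies. Give them weights $\frac12c_\Psi\pm\delta_\Psi$, where
$l\sum\delta_\Psi|\Psi|^2=\eta_i$. This is possible with positive weights for
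large $l$, since the $|\Psi|^2$ span $\cP_{2D}$. The family remains balanced.
Its stress changes by the $i$th term plus a constant element of $\mathcal N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{base}]
The metric on $G$ and its inverse have degree at most two in $e$. By
\eqref{level}, the coordinates of $T_g$ therefore lie in a space $\cP_{D'}$
independent of $m,Q,I,\Lambda$. For fixed $m,Q,I$ we have
\[
T_g=T_0+\Ric_0+O(\Lambda^{-1}),
\]
and on $B_0$ the error is a constant multiple of $\varpi\,dr^2$. Since $R_g$ is
constant, $T_g$ fails to be admissible only because $\kappa_{T_g}$ may vary. We
claim that
\[
\kappa_{T_g}=\text{const}+\vartheta(s),\qquad
\vartheta=O(\Lambda^{-3})\ \text{ in }\cP_{D'} .
\]
Indeed, the $H_0$-trace of the Ricci tensor of $G$ is analytic in the
$\epsilon e_a$ and in $\Lambda^{-1}$. It is even in each $e_a$, and symmetric in
the indices $a$ when $\Lambda^{-1}=0$. As $|e|=1$, its variable part is
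$O(\epsilon^2/\Lambda+\epsilon^4)$. The other terms of \eqref{level} on $G$
carry a factor $\Lambda^{-1}$, and their $H_0$-trace has no term linear in
$\epsilon$. This proves the claim.

We remove $\vartheta$ with a small balanced family. By Lemma~\ref{nash}, there
are bases $\phi_i$ over $\Q$ of a fixed space $\cP_{D''}$ such that
$\sum a_i|\phi_i|^2=1$ with $a_i>0$, and the $|\phi_i|^2$ span
$\cP_{2D''}\supset\cP_{D'}$. Form functions $\Psi_i$ as in \eqref{Psi}, with
$\tau=0$ and with a common $(\kappa,\nu)$. The stationary function $W_0=kv$ has
type $(m^2-1,0)$. Since $1\in\cP_d$, for sufficiently divisible $Q$ there are
weights $q=O(\Lambda)$ with $U_q=\frac12\Lambda(m^2-1)\sigma_b$, where
$\sigma_b$ is diagonal. Take highest weights $|q_{ab}|$, and let $W_\pm$ be the
corresponding stationary functions with $\sigma_bv=\pm v$. The functions
\[
\Psi_i\otimes W_-\otimes W_0\qquad\text{and}\qquad\Psi_i\otimes W_+
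\]
all have the same eigenvalue. Give them nonnegative weights $ta_i+\delta_i$ and
$ta_i-\delta_i$, where $(m^2-1)\sum\delta_i|\phi_i|^2=\vartheta$ and
$t,\delta_i=O(\Lambda^{-3})$. This family is balanced. Its stress $T_2$ is
$O(\Lambda^{-3}\Lambda^2)$, and $\kappa_{T_2}=\text{const}+\vartheta$.

Thus $T_g-T_2-\Ric_0$ is admissible and tends to $T_0$ as $\Lambda\to\infty$. It
lies in a fixed finite-dimensional affine space of admissible tensors whose
$B_0$-parts have the form $T_0+\varpi\zeta\,dr^2$. In this space choose a small
simplex with $T_0$ in its interior. Choose $m,Q,I$ so that Lemma~\ref{realize}
applies to all its vertices and the preceding construction is possible. Then
take $\Lambda$ large. By convexity, $T_g$ is the stress of a balanced family of
rational eigenfunctions, all with eigenvalue greater than $2\lambda$.

For this finite family, the conditions that it be balanced and have stress $T_g$
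are linear equations over $\Q$ for the weights. They have a nonnegative real
solution, and hence a nonnegative rational one. Grouping the members by
eigenvalue and normalizing gives the maps $\Phi_i$ and rational numbers $c_i$.

The assertions about $L$ hold when $\delta$, $\epsilon_0$ and $\Lambda^{-1}$ are
small. The behaviour at infinity follows because the elements of $\cR$ and the
$\sqrt{\omega_\tau}$ are smooth functions of $1/r$ there.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the solution of Theorem~\ref{base}. If $\Phi_i$ takes values in
$S^{N_i-1}$, apply Theorem~\ref{lift} with $\mu=\mu_i$ and $N=N_i+3$. We obtain
a fibre $F_i$ with a small rational constant $c_i'$.

We first adjust $c_i$ to a multiple of $c_i'$. Let $a\in(0,2\lambda)$ be
rational. Take a circle with a rational generator $v$ of squared length $a$.
Write $2\lambda-a=\sum|v_k|^2$, where the $v_k$ are rational multiples of $v$.
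Consider $2$-spheres of curvatures $\mu_i/2$ and $\lambda+\frac12|v_k|^2$, with
area forms $\omega$ and $\omega_k$. As in Step~4 of Section~3, after a finite
quotient of the circle there is a circle bundle $A_i$ over their product with
curvature $v\omega+\sum v_k\omega_k$. Its projection $\pi$ to the first sphere,
rescaled to radius one, has eigenvalue $\mu_i$. Moreover
\[
\Ric_{A_i}=\lambda g_{A_i}+\tilde c_i\,\pi^*g_S,\qquad
\tilde c_i=1-\frac{2\lambda+a}{\mu_i}.
\]
Since $\mu_i>2\lambda$ and $c_i'$ is small, we can choose $a$ so that
$\tilde c_i>0$ and $c_i+\tilde c_i=k_ic_i'$ for an integer $k_i$. Replace $B$ by
$B\times\prod A_i$, and $\Phi_i$ by the normalization of
$(\sqrt{c_i}\,\Phi_i,\sqrt{\tilde c_i}\,\pi)$. Then \eqref{coupled} holds with
coefficients $k_ic_i'$.

Now attach $k_i$ copies of $F_i$ along $\Phi_i$, one at a time. The fibre volume
forms are constant, so the maps remain eigenmaps at each stage. By
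\eqref{lifteq}, the resulting metric on
\[
M=\R^3\times Y\times\prod_i\bigl(A_i\times F_i^{k_i}\bigr)
\]
satisfies $\Ric+\nabla^2f=\lambda g$. It is complete, because $r$ is proper and
$|\nabla r|=1$. Its curvature is bounded, by the behaviour at infinity in
Theorem~\ref{base}. We still have $\tr L=2/r$, so $\Delta f=3\lambda$. Taking
the trace of the soliton equation gives
\[
R\equiv(n-3)\lambda .
\]

For $r>0$ we have $\Ric(\partial_r,\cdot)=0$, and $\Ric=\lambda(1-rL)$ on the
level sets. The functions $|r\partial_r\Phi_i|$ are bounded independently of the
choice of fibres. So $rL$ is as small as we wish on the $F_i$. The Ricci
eigenvalues are therefore
\begin{equation}\label{spectrum}
0,\qquad \lambda\varrho,\qquad\lambda\varrho,\qquad
\text{and $n-3$ numbers close to }\lambda .
\end{equation}
Since $0<\varrho<1$, the shrinker is not rigid. Rescale so that
$\lambda=\frac12$. Products with round spheres of Einstein constant $\frac12$
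give all sufficiently large dimensions.
\end{proof}

\section{Further consequences}

K\"ahler--Ricci shrinkers with $\Ric\ge0$ are products of a compact shrinker and
a Gaussian factor \cite{XZ,TC}. It is asked in \cite[Question~1.2]{TC} whether
the universal cover of every noncompact shrinker with $\Ric\ge0$ has a Euclidean
factor. Our examples give a negative answer.

\begin{proposition}
In every sufficiently large dimension there is a complete noncompact Ricci
shrinker, with bounded curvature and $\Ric\ge0$, whose universal cover does not
split off a line.
\end{proposition}

\begin{proof}
A parallel vector field lies in the kernel of $\Ric$. By \eqref{spectrum}, this
kernel is spanned by $\partial_r$ wherever $r>0$. But $\partial_r$ is not
parallel, since $\tr L=2/r$.
\end{proof}

Constant scalar curvature also gives no dimension-independent gap for the Ricci
eigenvalues.

\begin{proposition}
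Let $q\ge3$ and $\eta>0$. For all large $n$ there is a nonrigid Ricci shrinker
with $\lambda=\frac12$ and $R\equiv(n-q)/2$, all of whose Ricci eigenvalues lie
within $\eta$ of $\{0,\frac12\}$.
\end{proposition}

\begin{proof}
Take the product of the example in Theorem~\ref{main} with the Gaussian soliton
on $\R^{q-3}$, and use \eqref{spectrum}.
\end{proof}

\begin{remark}
In the examples of Theorem~\ref{main}, the Ricci tensor has rank $n-3$ on the
minimum set of $f$ and rank $n-1$ elsewhere. By \cite{LLOQWZ}, the minimum set
is not totally geodesic. By \cite{LOWZ}, $\mathcal L_{\nabla f}\Ric\ne0$. Thus
none of the additional hypotheses in the rigidity criteria of
\cite{FG,LLOQWZ,LOWZ} follows from constant scalar curvature.
\end{remark}

\end{document}
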